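\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\hone}{\widehat{\mathbf 1}}
\newcommand{\alg}{\mathbf 1^{\mathrm{alg}}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\SHc}{\mathbf{SH}(k)^{\mathrm{cell}}}
\newcommand{\Spc}{\mathbf{Spc}}
\newcommand{\St}{\mathbf{St}}
\newcommand{\Stable}{\mathbf{Stable}}
\newcommand{\Comod}{\mathbf{Comod}}
\newcommand{\Mod}{\text{-}\mathbf{Mod}}
\newcommand{\DO}{\mathbf D_{\Omega}}
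\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator*{\colim}{colim}

\title[The non-cellular special fiber]{An algebraic model for the non-cellular special fiber of the motivic deformation}
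\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gheorghe, Wang and Xu identified the cellular modules over the $\C$-motivic cofiber of $\tau$ with Hovey's stable category of comodules over complex cobordism. We remove the cellularity hypothesis. We prove that all $p$-complete modules over the cofiber of $\tau$ are described by an explicit category of Nisnevich sheaves of complexes of $\MU_*\MU$-comodules, defined using the cobordism rings of varieties paved by affine spaces. The equivalence has an integral form over every quasi-compact quasi-separated scheme. The main step is a presentation of cellular motivic spectra in which the only generators are paved varieties and their morphisms.

We also prove that the original statement does not extend literally: the compact objects of the whole special fiber do not embed, as a tensor category, in the perfect complexes of comodules over any flat Hopf algebroid.
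\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Over $\C$, the $p$-complete motivic sphere $\hone$ has a self-map $\tau$ of bidegree $(0,-1)$, which makes $p$-complete motivic spectra into a one-parameter family. The special fiber of this family is the category of modules over the $E_\infty$-algebra $C\tau=\hone/\tau$. Gheorghe, Wang and Xu \cite[Theorem 1.1 and Corollary 1.2]{GWX} proved that its \emph{cellular} part is Hovey's stable category of even comodules over the $p$-completion of $\MU_*\MU$. Cellular modules are those built from spheres. Their theorem therefore leaves out most algebraic varieties, beginning with elliptic curves. In this paper we describe the entire special fiber.

\subsection{Main results}

A smooth quasi-projective variety $Y$ is \emph{paved} if it is stratified by affine spaces. Its cobordism ring $\Omega^*(Y)$ is a commutative algebra in $\MU_*\MU$-comodules. Over $\C$ it is simply $\MU^{2*}(Y(\C))$.

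For a scheme $S$ over a ground ring $k$, we define a category $\DO(S)$. Roughly, an object assigns a complex of comodules $F(X)$ to each smooth $S$-scheme $X$, and an action of $\Omega^*(Y)$ on $F(X)$ to each morphism from $X$ to a paved variety $Y$. It must satisfy Nisnevich descent, $\A^1$-invariance and the $\PP^1$-bundle formula. The precise version is Definition~\ref{def:DO}.

Our first result says that this is the special fiber. We write $R\Mod(S)$ for the category of all $R$-modules in the stable motivic category $\SH(S)$.

\begin{thm}\label{thm:main}
Let $k$ be a principal ideal domain, for example a field or $\Z$. There is a cellular $E_\infty$-algebra $\alg\in\SH(k)$ such that, for every quasi-compact quasi-separated $k$-scheme $S$, there is an equivalence of symmetric monoidal stable $\infty$-categories
\[
\alg\Mod(S)\simeq \DO(S).
\]
For $S=\Spec k$, the cellular modules form a full subcategory equivalent to Hovey's stable category of even $\MU_*\MU$-comodules. Moreover:
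\begin{enumerate}
\item if $k=\C$, then the $p$-completion of $\alg$ is $C\tau$;
\item if $k=\F_p$, then the $p$-completion of $\alg$ is $\hone$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Let $S$ be quasi-compact and quasi-separated.
\begin{enumerate}
\item If $S$ is a scheme over $k=\C$, then $C\tau\Mod(S)^\wedge_p\simeq\DO(S)^\wedge_p$ for every prime $p$. Without completing the categories, $C\tau\Mod(\C)$ is the category of modules over the $p$-completed unit of $\DO(\C)$.
\item If $S$ is a scheme over $k=\F_p$, then $\SH(S)^\wedge_p\simeq\DO(S)^\wedge_p$.
\end{enumerate}
\end{cor}

Other proofs of the cellular theorem over $\C$ are in \cite{Kra,Pst,GIKR}. Extensions to cellular or Artin--Tate objects over other fields are in \cite{BHS,BBX}. In characteristic $p$, Bachmann \cite{Bac} showed that the $p$-complete category is $\Z$-linear. Bachmann and Hopkins \cite{BH} recently proved the Hopkins--Morel equivalence over every base and computed the $p$-complete stable stems in characteristic $p$. We use their work whenever $k$ is not a field of characteristic zero, and part (2) of Theorem~\ref{thm:main} is essentially their computation.

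The closest earlier result without a cellularity hypothesis is due to Bachmann, Kong, Wang and Xu \cite{BKWX}. Over a field, with the exponential characteristic inverted, they describe all modules over the Chow truncation $\one_{c=0}$ of the sphere. Over $\C$, the $p$-completion of $\one_{c=0}$ has the same homotopy groups as $C\tau$. It is nevertheless a different ring, as we prove below, so their theorem concerns a different category.

It follows formally from \cite{GWX} that the special fiber is $\Z$-linear, and hence has some differential graded model. The content of Theorem~\ref{thm:main} is a specific model. In this respect it resembles the identification of modules over motivic cohomology with Voevodsky's motives \cite{RO}.

Our model is a localization of a derived category. One might hope for more, namely that the whole special fiber is described by comodules over a larger Hopf algebroid, or by a heart containing the smooth projective varieties as in \cite{BKWX}. Our second result shows that both hopes fail.

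\begin{thm}\label{thm:neg}
Let $k=\C$ and let $p$ be any prime.
\begin{enumerate}
\item Let $\mathfrak X$ be the stack associated with a flat commutative Hopf algebroid. There is no fully faithful exact symmetric monoidal functor from the compact objects of $C\tau\Mod(\C)$ to $\Perf(\mathfrak X)$.
\item No $t$-structure on $C\tau\Mod(\C)$ has $C\tau\otimes X_+$ in its heart for every smooth projective $X$.
\item The motivic spectra $C\tau$ and $(\one_{c=0})^\wedge_p$ are not equivalent.
\end{enumerate}
\end{thm}

Part (1) includes evenly graded Hopf algebroids, since a grading is an action of $\mathbb G_m$.

\subsection{The stable $\infty$-category $\DO(S)$}

From now on $k$ is a principal ideal domain, and a \emph{variety} is a smooth quasi-projective $k$-scheme.

\begin{defn}
A \emph{paving} of a variety $Y$ is a chain of open subschemes $Y=U_0\supset U_1\supset\dots\supset U_l=\emptyset$ such that each reduced complement $U_{j-1}\setminus U_j$ is isomorphic to an affine space over $k$. These complements are the \emph{cells}. Let $\cV$ be the ordinary category of varieties that admit a paving, with all morphisms of $k$-schemes.
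\end{defn}

Let $L=\MU_{2*}$, and let $\Comod$ be the abelian category of evenly graded $\MU_*\MU$-comodules. We write $M(n)$ for the shift of $M$ by internal degree $2n$. For $Y\in\cV$, put
\[
\Omega_*(Y)=\MGL_{2*,*}(Y),\qquad \Omega^*(Y)=\MGL^{2*,*}(Y).
\]
These are dual comodules, finite free over $L$, and they satisfy the K\"unneth formula (Lemma~\ref{lem:paved}).

Let $\St$ be Hovey's stable category \cite{Hov}. It is the Ind-completion of the thick subcategory of $\mathcal D^b(\Comod)$ generated by the $L(n)$. This thick subcategory contains every comodule that is finite free over $L$, as one sees by filtering by the degrees of the generators.

\begin{defn}
Let $\cI_S$ be the category whose objects are $k$-morphisms $(X\to Y)$, where $X$ is smooth and finitely presented over $S$, and $Y\in\cV$. Its morphisms are commutative squares, with the map on sources defined over $S$. Define a presheaf of commutative algebras in $\Comod$ by
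\[
\cO(X\to Y)=\Omega^*(Y).
\]
Let $\cA_S$ be the abelian category of presheaves of $\cO$-modules in $\Comod$. For $i\in\cI_S$, let $\cO[i]$ be the free module on $i$. Let $\Stable(\cA_S)$ be the Ind-completion of the thick subcategory of $\mathcal D^b(\cA_S)$ generated by the $\cO[i](n)$.
\end{defn}

By Lemma~\ref{lem:stable}, an object $F$ of $\Stable(\cA_S)$ is the same as a presheaf of $\cO$-modules in $\St$. We abbreviate $F(X\to\Spec k)$ to $F(X)$.

\begin{defn}\label{def:DO}
The category $\DO(S)$ is the full subcategory of $\Stable(\cA_S)$ spanned by the objects $F$ with the following properties.
\begin{enumerate}
\item The map $F(X)\to F(X\to Y)$ is an equivalence for all $(X\to Y)\in\cI_S$.
\item The presheaf $X\mapsto F(X)$ is an $\A^1$-invariant Nisnevich sheaf.
\item The map $F(X)\otimes\Omega^*(\PP^1)\to F(X\times\PP^1\to\PP^1)$ given by the module structure is an equivalence for all $X$.
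\end{enumerate}
Its tensor product is the localization of the tensor product over $\cO$.
\end{defn}

Condition (1) is modeled on the definition of a crystal: the variety $Y$ supplies operators, but does not change the complex.

The reason that such little structure suffices is the following theorem, which does not mention $\tau$. Let $\SHc$ be the localizing subcategory of $\SH(k)$ generated by the spheres, and let $\cP(\cV)$ denote presheaves of spaces on $\cV$.

\begin{thm}\label{thm:epi}
The functor $\rho\colon\cP(\cV)\to\SHc$ that sends $Y$ to $\Sigma^\infty_+Y$ is an epimorphism of presentably symmetric monoidal $\infty$-categories. In other words, the space of colimit-preserving symmetric monoidal extensions to $\SHc$ of a symmetric monoidal functor on $\cV$ is empty or contractible.
\end{thm}

\begin{remark}
Pstr\k{a}gowski \cite{Pst} and Haine--Pstr\k{a}gowski \cite{HP} describe motivic categories as sheaves on $\infty$-categories of pure objects. Those descriptions take the stable motivic mapping spaces as input, while $\cV$ has only morphisms of varieties. We borrow from these papers and from \cite{BKWX} the idea of removing negative Chow--Novikov degrees using the finite Thom spectra that approximate $\MGL$. The passage from motivic maps to morphisms of varieties rests on the affine representability theorems of Asok, Hoyois and Wendt \cite{AHW2,AHW3}.
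\end{remark}

\subsection{Organization}

Part 1 proves Theorem~\ref{thm:epi}. Section~\ref{sec:paved} collects the results we quote and enlarges $\cV$ by adding quadrics. Section~\ref{sec:pres} reconstructs cellular spectra from the enlarged category.

Part 2 treats the special fiber. We prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in Section~\ref{sec:model}, and Theorem~\ref{thm:neg} in Section~\ref{sec:ell}. Section~\ref{sec:ques} lists what remains open.

\subsection{Conventions and notation}

\begin{enumerate}
\item $\Spc(S)$ is the $\infty$-category of motivic spaces and $T=(\PP^1,\infty)$. Thus $T^n=S^{2n,n}$ and $\SH(S)=\Spc(S)_*[T^{-1}]$. We omit $\Sigma^\infty$ where this is harmless. The Chow--Novikov degree of $S^{s,w}$ is $s-2w$.
\item $\Map$ denotes mapping spaces and $\map$ mapping spectra. We index $t$-structures homologically.
\item A \emph{tensor category} is a presentably symmetric monoidal $\infty$-category. A \emph{tensor functor} is symmetric monoidal and preserves colimits. To \emph{invert} a set of maps in a tensor category is to localize at their tensor products with all objects.
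\item Inverting maps, passing to pointed objects, stabilizing, and making an object invertible \cite{Rob} are epimorphisms of tensor categories. If $f$ and $gf$ are epimorphisms, so is $g$. If $\mathcal X\to\mathcal Y$ is an epimorphism, then $\cE\otimes_{\mathcal X}\cE'\simeq\cE\otimes_{\mathcal Y}\cE'$ for tensor categories $\cE,\cE'$ under $\mathcal Y$.
\item An \emph{affine bundle} is a torsor under a vector bundle.
\item We use the $p$-completion of the sphere, where \cite{GWX} uses the $H\F_p$-completion. Over $\C$ they have the same homotopy groups \cite{HKO}.
\end{enumerate}

\part{A presentation of cellular spectra}

The goal of this part is to build $\SHc$ from a $1$-category of varieties using only epimorphisms. Maps to spheres of non-negative Chow--Novikov degree will be represented by morphisms to affine quadrics. Those of negative degree will be accounted for by relations coming from Grassmannians.

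\section{Paved varieties and quadrics}\label{sec:paved}

We first recall two results from the literature.

\begin{thm}\label{thm:mgl}
Over $k$, we have $\MGL_{2n+i,n}=0$ for $i<0$, and the Hopf algebroid $(\MGL_{2*,*},\MGL_{2*,*}\MGL)$ is isomorphic to $(\MU_{2*},\MU_{2*}\MU)$.
\end{thm}

This is a standard consequence of the Hopkins--Morel equivalence $\MGL/(a_1,a_2,\dots)\simeq H\Z$, proved in \cite{Hoy1} over fields away from the characteristic and in \cite[Section 1.2]{BH} over every base. That equivalence gives a convergent spectral sequence from $H^{*,*}(k;\Z)\otimes L$ to $\MGL_{*,*}$; see \cite[Section 8]{Hoy1} and \cite{Spi}. Since $k$ has dimension at most one and $\Pic(k)=0$, the only nonzero group $H^{a,w}(k;\Z)$ with $a\geq 2w$ or $w<0$ is $H^{0,0}=\Z$.

For $n\geq1$, let $Q_{2n}\subset\A^{2n+1}$ be the quadric $\sum_{i=1}^n x_iy_i=z(1-z)$. For a presheaf $F$, let $\Sing F=|F(-\times\Delta^\bullet)|$, where $\Delta^\bullet$ is the cosimplicial scheme of algebraic simplices.

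\begin{thm}\label{thm:quadrics}\leavevmode
\begin{enumerate}
\item There is a pointed motivic equivalence $T^{\wedge n}\simeq Q_{2n}$ \cite[Theorem 2]{ADF}.
\item We have $Q_{2n}\cong\SO_{2n+1}/\SO_{2n}$, and the torsor $\SO_{2n+1}\to Q_{2n}$ is Zariski locally trivial \cite[Theorem 1]{Aso}.
\item Let $G$ be a split reductive group and $U$ a smooth affine $k$-scheme. Every Nisnevich locally trivial $G$-torsor on $U\times\A^d$ is extended from $U$. See \cite[Theorem 2.4]{AHW3} for fields and \cite[Theorem 4.1]{GL} in general.
\item For every smooth affine $U$, the map $(\Sing Q_{2n})(U)\to\Map_{\Spc(k)}(U,Q_{2n})$ is an equivalence. This follows from (2) and (3) by \cite[Theorem 2.4.2]{AHW2}; for fields it is \cite[Theorem 2]{Aso}.
\end{enumerate}
\end{thm}

The quadrics need not be paved, so we temporarily enlarge $\cV$.

\begin{defn}
Let $\cW$ be the smallest full subcategory of varieties that contains $\cV$ and the $Q_{2n}$, and is closed under products and total spaces of affine bundles.

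A \emph{paving cover} of a variety $W$ is a smooth morphism $\widetilde W\to W$ with Zariski local sections, such that $\widetilde W$ is paved and $Y\times_W\widetilde W$ is paved for every morphism $Y\to W$ with $Y$ paved.
\end{defn}

\begin{lemma}\label{lem:paved}\leavevmode
\begin{enumerate}
\item Paved varieties are closed under products, affine bundles and projective bundles.
\item For $W\in\cW$, the spectrum $W_+$ is a finite iterated extension of spheres $T^n$, and $\MGL\otimes W_+$ is a finite sum of modules $T^n\otimes\MGL$. In particular, $\Omega_*(W)=\MGL_{2*,*}(W)$ is finite free over $L$, the K\"unneth formula holds, and $\MGL^{2n+i,n}(W)=0$ for $i>0$.
\item Every $W\in\cW$ has a paving cover.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Y'\to Y$ is a smooth morphism of varieties, $Y$ is paved, and the preimage of each cell is paved, then $Y'$ is paved. Vector bundles on $\A^d_k$ are trivial by the Quillen--Suslin theorem, and hence so are affine bundles. This proves (1).

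For a paving, homotopy purity gives $U_{j-1}/U_j\simeq T^{\wedge c_j}$, where $c_j$ is the codimension of the cell. So the first claim of (2) holds for paved varieties. It holds for quadrics, and it passes to products and affine bundles. The extensions split after tensoring with $\MGL$, by Theorem~\ref{thm:mgl}.

For (3), a paved variety covers itself. Products of paving covers are paving covers, and so are their pullbacks along affine bundles. It remains to treat $Q_{2n}$.

Let $G$ be split reductive, with split maximal torus $H$ contained in a Borel subgroup $B$. Then $G/H$ is paved, because $G/H\to G/B$ is trivial over each Bruhat cell and its fiber $B/H$ is an affine space. Take $H$ to be the diagonal torus of $\SO_{2n}$, which is also maximal in $\SO_{2n+1}$. Then $\SO_{2n+1}/H\to Q_{2n}$ has paved source, and it is the bundle with paved fiber $\SO_{2n}/H$ associated with a Zariski locally trivial $\SO_{2n}$-torsor. The pullback of this torsor along any map $\A^d_k\to Q_{2n}$ is extended from $k$. Over $k$ it reduces to a Borel subgroup by the valuative criterion, so it is trivial because $\Pic(k)=0$. Hence the pullback of the bundle to any paved variety is paved.
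\end{proof}

Write $\iota\colon\cV\to\cW$ for the inclusion. Restriction $\iota^*\colon\cP(\cW)\to\cP(\cV)$ is a tensor functor with a fully faithful right adjoint, so it is an epimorphism. Let $\rho_\cV$ and $\rho_\cW$ be the tensor functors from these presheaf categories to $\Spc(k)$ that send each variety to itself.

\begin{lemma}\label{lem:restrict}
There is an equivalence of tensor functors $\rho_\cV\,\iota^*\simeq\rho_\cW$.
\end{lemma}

\begin{proof}
The counit gives a transformation $\rho_\cV\iota^*=\rho_\cW\iota_!\iota^*\to\rho_\cW$. It is monoidal because both functors preserve finite products. Both also preserve colimits, so it suffices to check that
\[
\colim_{Y\to W,\ Y\in\cV}Y\longrightarrow W
\]
is an equivalence in $\Spc(k)$ for each $W\in\cW$.

Let $\widetilde W_\bullet$ be the \v Cech nerve of a paving cover. The varieties $\widetilde W_j$ and $Y\times_W\widetilde W_j$ are all paved. Colimits in $\cP(\cV)$ are stable under base change, so $\colim_Y (Y\times_W\widetilde W_j)\simeq\widetilde W_j$ in $\cP(\cV)$, and hence in $\Spc(k)$. Zariski descent now gives
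\[
\colim_Y Y\simeq\colim_Y|Y\times_W\widetilde W_\bullet|\simeq|\widetilde W_\bullet|\simeq W.\qedhere
\]
\end{proof}

\section{Reconstructing cellular spectra}\label{sec:pres}

In this section we factor $\cP(\cW)\to\SHc$ through a chain of epimorphisms
\[
\cP(\cW)\to\cG_0\to\cG\to\cG[T^{-1}]\to\cC\to\cC/\cN,
\]
and prove that the last term is $\SHc$. We write $\rho$ for the realization functor out of any of these categories.

\subsection{Non-negative Chow--Novikov degrees}

Let $\cG_0$ be obtained from $\cP(\cW)_*$ by inverting affine bundles. Its objects are the pointed presheaves that send affine bundles to equivalences. Let $r$ be the right adjoint of $\rho\colon\cG_0\to\Spc(k)_*$, so that $r(Z)(W)=\Map_{\Spc(k)}(W,Z)$.

\begin{lemma}\label{lem:naive}
The unit $Q_{2n}\to r(Q_{2n})$ is an equivalence in $\cG_0$.
\end{lemma}

\begin{proof}
By Jouanolou's lemma, each $W\in\cW$ has an affine bundle $J\to W$ with $J$ affine. The terms of its \v Cech nerve are affine, lie in $\cW$, and are iterated affine bundles over $W$. Every map from an affine scheme to $W$ lifts to $J$, so this nerve resolves the presheaf represented by $W$ on affine objects. It follows that every object of $\cG_0$ is right Kan extended from the affine objects of $\cW$.

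Thus a map of presheaves that is an equivalence on affine objects becomes an equivalence in $\cG_0$. By Theorem~\ref{thm:quadrics}(4), this applies to $\Sing Q_{2n}\to r(Q_{2n})$. Finally, $Q_{2n}\to\Sing Q_{2n}$ is an $\A^1$-equivalence.
\end{proof}

By the lemma, the equivalence of Theorem~\ref{thm:quadrics}(1) lifts to a map $e_n\colon T^{\wedge n}\to Q_{2n}$ in $\cG_0$. Let $\cG$ be obtained from $\cG_0$ by inverting all the $e_n$. It is generated by the compact objects $W_+$. In $\cG$ we have $T^{\wedge n}\simeq r(T^{\wedge n})$, and therefore
\begin{equation}\label{eq:unstable}
\Map_\cG(A,T^{\wedge n})\simeq\Map_{\Spc(k)_*}(\rho A,T^{\wedge n})\qquad(A\in\cG,\ n\geq1).
\end{equation}
In $\Spc(k)_*$, the cyclic permutation of $T^{\wedge3}$ is homotopic to the identity, and the reduced diagonal $T\to T\wedge T$ is null because $T$ is a suspension. By \eqref{eq:unstable}, both statements hold in $\cG$.

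The first statement implies that $\cG[T^{-1}]$ is the category of sequences $(A_n)$ in $\cG$ with equivalences $A_n\simeq\Omega_TA_{n+1}$ \cite[Corollary 2.22]{Rob}. Let $\cC$ be the stabilization of $\cG[T^{-1}]$. We call the objects $T^a\otimes W_+$, for $a\in\Z$ and $W\in\cW$, \emph{basic}. They are compact generators of $\cC$ and are closed under tensor products.

An object of $\cC$ is a sequence of presheaves of spectra $E_n$ on $\cW$ that invert affine bundles, are local for the maps $W_+\wedge e_m$, and come with equivalences $E_n\simeq\Omega_TE_{n+1}$. The suspension spectra of $W_+\wedge T^{\wedge m}$ and $W_+\wedge Q_{2m}$ are retracts of representables. Hence all these conditions are preserved by sectionwise truncation, and can be checked on $\Omega^\infty E_n$ when the $E_n$ are connective. This has two consequences.
\begin{enumerate}
\item Sectionwise truncation defines a $t$-structure on $\cC$. The connective part $\cC_{\geq0}$ is generated by the basic objects under colimits and extensions, so it is closed under tensor products.
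\item The functor $\Omega^\infty$ identifies $\cC_{\geq0}$ with the category of grouplike commutative monoids in $\cG[T^{-1}]$.
\end{enumerate}

\begin{lemma}\label{lem:additive}
For $M\in\cC_{\geq0}$, the counit $\Sigma^\infty\Omega^\infty M\to M$ is an equivalence.
\end{lemma}

\begin{proof}
We first show that $\Sigma^\infty\colon\cG[T^{-1}]\to\cC_{\geq0}$ preserves finite products, by the argument familiar from ordinary spectra. To a sequence of pointed presheaves $A_n$ with maps $T\wedge A_n\to A_{n+1}$, associate the object
\[
|A|=\colim_n T^{-n}\otimes\Sigma^\infty A_n\in\cC.
\]
This construction preserves colimits, and $|A|\simeq\Sigma^\infty A$ for $A\in\cG[T^{-1}]$. For two such objects $A$ and $B$, the levelwise cofiber of $A\vee B\to A\times B$ has terms $A_n\wedge B_n$. Its structure maps are the composites
\[
T\wedge A_n\wedge B_n\longrightarrow T\wedge T\wedge A_n\wedge B_n\longrightarrow A_{n+1}\wedge B_{n+1},
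\]
where the first map is the reduced diagonal. They are null in $\cG$. So the associated object of $\cC$ is zero, and $\Sigma^\infty(A\times B)\simeq\Sigma^\infty A\oplus\Sigma^\infty B$.

Since $\Sigma^\infty$ and $\Omega^\infty$ both preserve finite products, their adjunction lifts to grouplike commutative monoids on both sides. The category $\cC_{\geq0}$ is additive, so the lifted right adjoint is the equivalence in (2). Hence the lifted counit is an equivalence. Its underlying map is the counit in the statement.
\end{proof}

Let $\rho_*$ be the right adjoint of $\rho\colon\cC\to\SHc$.

\begin{prop}\label{prop:connective}
The unit map $\one\to\rho_*\one$ identifies $\one\in\cC$ with the connective cover $(\rho_*\one)_{\geq0}$. In particular,
\[
\Map_\cC(B,\one)\simeq\Map_{\SH(k)}(\rho B,\one)\qquad\text{for }B\in\cC_{\geq0}.
\]
\end{prop}

\begin{proof}
By compactness, the space of maps $T^{-a}\wedge W_+\to\one$ in $\cG[T^{-1}]$ is
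\[
\colim_n\Map_\cG(T^{\wedge(n-a)}\wedge W_+,T^{\wedge n}).
\]
The same formula holds in $\SH(k)$, with $\Spc(k)_*$ in place of $\cG$. By \eqref{eq:unstable}, the unit of $\cG[T^{-1}]$ is therefore $\Omega^\infty\big((\rho_*\one)_{\geq0}\big)$. Now apply $\Sigma^\infty$ and Lemma~\ref{lem:additive}.
\end{proof}

\subsection{Negative Chow--Novikov degrees}

Let $\cN\subset\cC$ be the localizing subcategory generated by the compact objects $K$ with $\rho K=0$. It is a tensor ideal. Let $N=(\rho_*\one)_{\leq-1}$, which is the cofiber of $\one\to\rho_*\one$. For a basic object $B$ we have
\begin{equation}\label{eq:N}
\pi_{-i}\map(B,N)=\begin{cases}[\rho B,S^{i,0}]&i>0,\\0&i\leq0.\end{cases}
\end{equation}
We will show that $N$ vanishes in $\cC/\cN$.

Consider a projective paved variety $Y$ of pure relative dimension $d$, together with a point $y\in Y(k)$ that is the first cell of a paving. Then $Y\setminus y$ is paved. Put
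\[
P(Y)=T^{-d}\otimes Y_+,\qquad P'(Y)=T^{-d}\otimes(Y\setminus y)_+.
\]
The collapse map $Y_+\to Y/(Y\setminus y)\simeq T^d$ gives a cofiber sequence $\rho P'(Y)\to\rho P(Y)\to\one$ in $\SH(k)$. By Proposition~\ref{prop:connective}, the second map lifts to
\[
f_Y\colon P(Y)\to\one
\]
in $\cC$, and the nullhomotopy of the composite lifts as well. So there is a map
\begin{equation}\label{eq:syzygy}
P'(Y)[1]\longrightarrow\operatorname{cofib}(f_Y)
\end{equation}
in $\cC$ that $\rho$ sends to an equivalence. Such pairs $(Y,y)$ are closed under products, and $f_{Y\times Y'}\simeq f_Y\otimes f_{Y'}$.

\begin{lemma}\label{lem:kill}
There is a sequence of such pairs $Y_1,Y_2,\dots$ with the following property. If $B$ is basic, $i>0$, and $z\colon\rho B\to S^{i,0}$ is a map, then $z\otimes\rho(f_{Y_s})$ is null for all large $s$.
\end{lemma}

\begin{proof}
Let $G_s$ be the Grassmannian of $s$-planes in $\A^{2s}$, with tautological subbundle $\gamma$ and quotient bundle $\gamma'$. We have $\MGL=\colim_sM_s$, where $M_s=\Th_{G_s}(\gamma-s)$. The unit $\one\to M_s$ is the inclusion of the fiber over a base point, which we take to be the first cell of a Schubert paving. By Lemma~\ref{lem:paved}(2) and compactness, $z$ becomes null in $S^{i,0}\otimes M_s$ for all large $s$.

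Write $\Theta$ for tangent bundles. The bundle $\Theta_{G_s}=\Hom(\gamma,\gamma')$ is a quotient of a trivial bundle. Let $V$ be the direct sum of the kernel and $\gamma'$, so that $[\Theta_{G_s}]+[V]+[\gamma]$ is the class of a trivial bundle in $K_0(G_s)$. Let $Y_s$ be the bundle of lines in the sum of $V$ and a trivial line bundle. Let $\sigma\colon G_s\to Y_s$ be the section given by the trivial summand, and let $y$ be the image of the base point. There is a paving of $Y_s$ with first cell $y$. The normal bundle of $\sigma$ is $V$, so
\[
\sigma^*(d-\Theta_{Y_s})=\gamma-s\quad\text{in }K_0(G_s),
\]
where $d$ is the relative dimension of $Y_s$.

By Atiyah duality \cite[Section 6]{Hoy2}, the dual of $\rho(f_{Y_s})$ is the inclusion $\one\to\Th_{Y_s}(d-\Theta_{Y_s})$ of the fiber over $y$. Up to an automorphism of $\one$, this factors through the unit $\one\to M_s$ by means of $\sigma$. Hence $z\otimes\rho(f_{Y_s})^\vee$ is null for large $s$, and so is its adjoint $z\otimes\rho(f_{Y_s})$.
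\end{proof}

\begin{prop}\label{prop:negative}
The image of $N$ in $\cC/\cN$ is zero.
\end{prop}

\begin{proof}
Put $P_t=P(Y_1\times\dots\times Y_t)$, and define $P'_t$ and $f_t\colon P_t\to\one$ in the same way. The maps $\mathrm{id}\otimes f_{Y_{t+1}}\colon P_{t+1}\to P_t$ make these objects into a tower over $\one$. We claim that
\begin{equation}\label{eq:efface}
\colim_t\map(A\otimes P_t^{\otimes j},N)=0\qquad(A\text{ compact},\ j\geq1).
\end{equation}
It suffices to treat basic $A$. By \eqref{eq:N}, a homotopy class at stage $t$ is a map $z\colon\rho(A\otimes P_t^{\otimes j})\to S^{i,0}$ with $i>0$. Its image at a stage $s>t$ factors through $z\otimes\rho(f_{Y_s})$, so it vanishes for large $s$ by Lemma~\ref{lem:kill}.

Now let $x\colon A\to N$ be any map from a compact object. We show that $x$ factors through a compact object of $\cN$. Choose $m\geq1$ such that $A[m]$ is connective, and let $Z_t$ be the cofiber of $f_t$. The fiber $J_t$ of $\one\to Z_t^{\otimes m}$ is the colimit of a punctured $m$-cube with vertices $P_t^{\otimes j}$, $1\leq j\leq m$, naturally in $t$. By \eqref{eq:efface}, we have $\colim_t\map(A\otimes J_t,N)=0$. So for large $t$, the map $x$ vanishes on $A\otimes J_t$ and extends to
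\[
x'\colon A\otimes Z_t^{\otimes m}\longrightarrow N.
\]
The $m$th tensor power of \eqref{eq:syzygy} gives a cofiber sequence
\[
(P'_t)^{\otimes m}[m]\longrightarrow Z_t^{\otimes m}\longrightarrow K,
\]
where $K$ is compact and $\rho K=0$. The object $A\otimes(P'_t)^{\otimes m}[m]$ is connective and $N\in\cC_{\leq-1}$. Hence $x'$ factors through $A\otimes K$, as required.

The object $N$ is a filtered colimit of compact objects $A$, and each map $A\to N$ becomes null in $\cC/\cN$. Since $\cC/\cN$ is compactly generated, $N$ vanishes there.
\end{proof}

\subsection{The equivalence of categories}

\begin{thm}\label{thm:pres}
The functor $\rho\colon\cC/\cN\to\SHc$ is an equivalence.
\end{thm}

\begin{proof}
The object $\rho_*\one$ is right orthogonal to $\cN$. By Proposition~\ref{prop:negative}, it is the localization of $\one$. Therefore
\[
\map_{\cC/\cN}(B,T^n)\simeq\map_{\SH(k)}(\rho B,T^n)
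\]
for all $B$ and $n$. In particular, $\rho$ restricts to an equivalence from the localizing subcategory generated by the $T^n$ onto $\SHc$. It remains to see that this subcategory contains every basic object $B$.

By Lemma~\ref{lem:paved}(2), we have $\rho B\simeq\rho B'$ for some $B'$ in the thick subcategory generated by the $T^n$. By the displayed formula, this equivalence lifts to a map $B\to B'$ in $\cC/\cN$. Its cofiber $K$ is compact, and $\rho K=0$. By the Neeman--Thomason localization theorem, $K\oplus K[1]$ is the image of a compact object of $\cC$. That object is killed by $\rho$, so it lies in $\cN$. Thus $K=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:epi}]
By Theorem~\ref{thm:pres}, the functor $\cP(\cW)\to\SHc$ is a composite of epimorphisms. By Lemma~\ref{lem:restrict}, it is also the composite of the epimorphism $\iota^*$ with $\cP(\cV)\to\SHc$. So the latter is an epimorphism.
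\end{proof}

We also need a criterion for an extension to exist. For a tensor functor $G$ from $\cP(\cW)$ to a stable tensor category, write $G(T)$ for the cofiber of $G(\infty)\to G(\PP^1)$.

\begin{cor}\label{cor:extend}
Let $G\colon\cP(\cW)\to\cE$ and $u\colon\cE\to\cE'$ be tensor functors, with $\cE$ stable and $G(T)$ invertible. Suppose that $u$ kills no nonzero object of the thick subcategory $\cE_0$ generated by the $G(T)^a\otimes G(W)$. If $uG$ factors through $\SHc$, then so does $G$.
\end{cor}

\begin{proof}
We extend $G$ along the chain of epimorphisms at the start of this section. Pointing, making $T$ invertible, and stabilizing present no obstruction. The other steps require $G$ to invert affine bundles, to invert the $e_n$, and to kill the compact generators of $\cN$. Each of these requirements is the vanishing of certain objects of $\cE_0$. They vanish after applying $u$, since at each step the extension of $uG$ is unique.
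\end{proof}

\part{The special fiber}

In this part we apply Theorem~\ref{thm:epi} to the functor $\Omega_*$. We then use elliptic curves to show that the non-cellular part of the special fiber is not described by a Hopf algebroid.

\section{An algebraic model for all modules}\label{sec:model}

We use the following standard properties of $\St$; see \cite{Hov} and \cite[Sections 2 and 3]{Pst}. It has a $t$-structure, compatible with filtered colimits, whose heart is $\Comod$. Maps between shifts of objects of the heart are the $\Ext$ groups of $\Comod$. Tensoring with a comodule that is finite free over $L$ is $t$-exact, and agrees on the heart with the usual tensor product.

\subsection{The cellular part}

The next proposition is a form of the cellular theorems of \cite{GWX,BKWX}. We derive it from Part 1, since we need it over $k$ and compatibly with the functor $\Omega_*$ on $\cV$.

\begin{prop}\label{prop:phi}
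The symmetric monoidal functor $\Omega_*\colon\cV\to\St$ extends uniquely to a tensor functor $\phi\colon\SHc\to\St$. Let $\phi_*$ be its right adjoint, and define $\alg=\phi_*(L)$.
\begin{enumerate}
\item The functor $\phi$ identifies $\St$ with the category of $\alg$-modules in $\SHc$.
\item We have $\pi_{2w-s,w}\alg\cong\Ext^{s,2w}_{\MU_*\MU}(\MU_*,\MU_*)$.
\item The map $L=\MGL_{2*,*}\to\MGL_{*,*}(\alg)$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
The functor $\Omega_*$ is defined and symmetric monoidal on $\cW$. It takes values in compact objects of $\St$, and it sends $T$ to $L(1)$. The forgetful functor $u$ from $\St$ to the derived category $\mathcal D(L)$ of graded $L$-modules kills no nonzero compact object. By Corollary~\ref{cor:extend}, it suffices to extend $u\Omega_*$.

For this we use Bondarko's weight complex \cite{Bon}, which is symmetric monoidal \cite{Aok}. Let $\mathcal H$ be the additive $\infty$-category of finite sums of modules $T^n\otimes\MGL$. By Theorem~\ref{thm:mgl}, its mapping spectra are connective, and its homotopy category $h\mathcal H$ is that of finite free graded $L$-modules. Cellular $\MGL$-modules are thus additive presheaves of spectra on $\mathcal H$. Left Kan extension along $\mathcal H\to h\mathcal H$ gives a tensor functor from them to $\mathcal D(L)$. Its composite with $\MGL\otimes-$ extends $u\Omega_*$, by Lemma~\ref{lem:paved}(2). So $\phi$ exists, and it is unique by Theorem~\ref{thm:epi}.

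The functor $\phi$ sends the invertible compact generators $T^n$ to the compact generators $L(n)$. Hence $\phi_*$ is conservative, preserves colimits, and satisfies the projection formula. Part (1) follows by \cite[Proposition 5.29]{MNN}. Part (2) holds by adjunction.

For (3), the Thom spectrum $M_s$ of Lemma~\ref{lem:kill} is a twist of the cofiber of an inclusion of projective bundles over $G_s$. This is a map of paved varieties that is injective on $\Omega_*$. So $\phi(M_s)$ is the comodule $\MGL_{2*,*}(M_s)$. These identifications respect the unit and the transition maps, as one checks after applying $u$. Thus $\phi(\MGL)=\MU_*\MU$. By the projection formula,
\[
\MGL_{*,*}(\alg)=\Ext^{*,*}_{\MU_*\MU}(\MU_*,\MU_*\MU).
\]
This is the group of primitives of $\MU_*\MU$, and the map in (3) is the unit that identifies it with $L$.
\end{proof}

\subsection{Modules over cobordism rings}

\begin{lemma}\label{lem:stable}
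The category $\Stable(\cA_S)$ is equivalent to the category of $\cO$-modules in $\Fun(\cI_S^{\mathrm{op}},\St)$.
\end{lemma}

\begin{proof}
The latter category is compactly generated by the $\cO[i](n)$. Its sectionwise $t$-structure has heart $\cA_S$. The inclusion of the heart extends uniquely to an exact functor on $\mathcal D^b(\cA_S)$ \cite[Section 7.4]{BCKW}, and this functor commutes with evaluation at each $i$.

Evaluation at $i$ is exact, and so is its left adjoint $M\mapsto\cO[i]\otimes M$, because the values of $\cO[i]$ are free over $L$. Hence, for $F\in\cA_S$, evaluation identifies the graded maps from $\cO[i](n)$ to $F$ with $\Ext^*_{\Comod}(L(n),F(i))$ in both categories. The functor is therefore fully faithful on the thick subcategory generated by the $\cO[i](n)$. Now pass to Ind-completions.
\end{proof}

Let $\cL$ be the tensor category of modules over the presheaf $\Omega^*$ in $\Fun(\cV^{\mathrm{op}},\St)=\cP(\cV)\otimes\St$. It receives two tensor functors,
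\[
\cP(\cV)\to\cL,\quad Y\mapsto[Y],\qquad\qquad c\colon\St\to\cL,\quad M\mapsto\Omega^*\otimes M,
\]
where $[Y]$ is the free module on $Y$. By duality, a map $[Y]\to c(M)$ is the same as a map $\Omega_*(Y)\to M$. Let
\[
\kappa_Y\colon[Y]\longrightarrow c\,\Omega_*(Y)
\]
correspond to the identity. These maps are natural in $Y$ and compatible with products. The objects $[Y]\otimes c(M)$, with $M$ a comodule finite free over $L$, are closed under tensor products and have discrete mapping spaces. So no higher coherence is needed, and $\kappa$ is a symmetric monoidal natural transformation.

\begin{lemma}\label{lem:L}
Inverting all the $\kappa_Y$ in $\cL$ gives $\St$. The resulting tensor functor $\cP(\cV)\to\St$ is $\phi\rho$.
\end{lemma}

\begin{proof}
A module $F$ is local if and only if $F(Y')\otimes\Omega^*(Y)\to F(Y'\times Y)$ is an equivalence for all $Y,Y'\in\cV$. By the K\"unneth formula, this holds exactly when $c(F(\Spec k))\to F$ is an equivalence. Since $c$ is fully faithful, it identifies $\St$ with the localization. Under this identification, $\kappa$ is a monoidal equivalence from $Y\mapsto[Y]$ to $\Omega_*$.
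\end{proof}

\begin{lemma}\label{lem:DO}
The category $\DO(S)$ is obtained from $\Spc(S)\otimes_{\cP(\cV)}\cL$ by inverting $\kappa_{\PP^1}$.
\end{lemma}

\begin{proof}
The category $\cI_S$ has finite products, formed separately on sources and targets. The projection $\cI_S\to\Sm_S$ preserves them, and has the fully faithful right adjoint $X\mapsto(X\to\Spec k)$. So left Kan extension along the projection is a tensor localization, whose local objects are the presheaves satisfying condition (1) of Definition~\ref{def:DO}. Imposing (2) as well gives a tensor localization
\[
\ell\colon\cP(\cI_S)\otimes\St\longrightarrow\Spc(S)\otimes\St.
\]
The $\cO$-modules satisfying (1) and (2) are therefore the $\ell\cO$-modules in $\Spc(S)\otimes\St$.

The other projection $q\colon\cI_S\to\cV$ has the right adjoint $\delta(Y)=(Y_S\to Y)$. Thus $\cO=q^*\Omega^*=\delta_!\Omega^*$. It follows that $\ell\cO$ is the image of the algebra $\Omega^*$ under the tensor functor $\cP(\cV)\otimes\St\to\Spc(S)\otimes\St$ induced by $Y\mapsto Y_S$. Module categories commute with base change \cite[Section 4.8]{HA}, so the category of $\ell\cO$-modules is $\Spc(S)\otimes_{\cP(\cV)}\cL$.

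Finally, condition (3) says that $F$ is local for the tensor products of $\kappa_{\PP^1}$ with all $X\in\Sm_S$ and all objects of $\St$.
\end{proof}

\subsection{The equivalence of categories}

\begin{prop}\label{prop:kunneth}
Every $\kappa_Y$ becomes an equivalence in $\DO(S)$.
\end{prop}

\begin{proof}
The transformation $\kappa$ defines a tensor functor
\[
G\colon\cP(\cV)\longrightarrow\Fun(\Delta^1,\DO(S)),
\]
where arrows are tensored pointwise. Since $\kappa_{\PP^1}$ has been inverted, $G(T)$ is an equivalence $T\to c(L(1))$. So $G(T)$ is invertible, and $\Spc(S)\to\DO(S)$ factors through $\SH(S)$. Hence the source of $G$ factors through $\rho\colon\cP(\cV)\to\SHc$. The target of $G$ is $c\phi\rho$, which does too.

Apply Corollary~\ref{cor:extend} to $G\iota^*$, taking $u$ to be the functor that records the source and target of an arrow. Its hypothesis holds by Lemma~\ref{lem:restrict}. We obtain a tensor functor $\SHc\to\Fun(\Delta^1,\DO(S))$ that sends $Y_+$ to $\kappa_Y$ for $Y\in\cV$. The objects that it sends to equivalences form a localizing subcategory containing every $T^n$. So it sends all objects to equivalences.
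\end{proof}

\begin{proof}[Proof of the equivalence in Theorem~\ref{thm:main}]
There are equivalences of tensor categories
\begin{align*}
\DO(S)&\simeq\Spc(S)\otimes_{\cP(\cV)}\St\\
&\simeq\SH(S)\otimes_{\cP(\cV)}\St\\
&\simeq\SH(S)\otimes_{\SHc}\St\\
&\simeq\alg\Mod(S).
\end{align*}
The first follows from Lemmas~\ref{lem:L} and \ref{lem:DO} and Proposition~\ref{prop:kunneth}. The second holds because $T$ is already invertible in $\St$. The third is Theorem~\ref{thm:epi}. The fourth is Proposition~\ref{prop:phi}(1), together with base change for module categories. Proposition~\ref{prop:phi}(1) also gives the assertion about cellular modules.
\end{proof}

\subsection{The $p$-completion of $\alg$}

\begin{lemma}\label{lem:hurewicz}
Let $F$ be a cellular spectrum over a field, with $\MGL\otimes F=0$. Suppose that $\pi_{s,w}F=0$ whenever $s<w$ or $w<0$. Then $F=0$.
\end{lemma}

\begin{proof}
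Otherwise, let $b$ be the least value of $s-w$ for which $\pi_{s,w}F\neq0$. The unit of $\MGL$ factors through $\one/\eta$, and the cofiber of $\one/\eta\to\MGL$ is built from the cells $T^n$ with $n\geq2$; see \cite[Section 3]{Hoy1}. So for $s-w=b$ we have
\[
\pi_{s,w}F/\eta\,\pi_{s-1,w-1}F\cong\MGL_{s,w}F=0.
\]
Thus every element on this line is divisible by arbitrarily high powers of $\eta$. It is therefore zero, since the groups of negative weight vanish. This is a contradiction.
\end{proof}

\begin{proof}[Proof of parts (1) and (2) of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:phi}(2) and the normalized cobar complex, $\pi_{s,w}\alg=0$ if $s<w$ or $w<0$. By Proposition~\ref{prop:phi}(3), we have $\MGL_{*,*}(\alg/p)=L/p$.

Let $k=\C$. Then $\tau$ maps to zero in $(\alg)^\wedge_p$, so the unit extends to a map $C\tau\to(\alg)^\wedge_p$. Its reduction modulo $p$ is a map of cellular spectra. Since $\pi_{*,*}(\MGL/p)=(L/p)[\tau]$, this reduction induces an isomorphism on $\MGL$-homology. The homotopy of $C\tau$ is the Adams--Novikov $E_2$-page \cite[Theorem 1.3]{GWX}, so it too vanishes if $s<w$ or $w<0$. By Lemma~\ref{lem:hurewicz}, the map is an equivalence modulo $p$, and hence an equivalence. The $E_\infty$-structures agree because the one on $C\tau$ is unique \cite[Theorem 1.1 and Section 1.2]{Ghe}.

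Let $k=\F_p$. By \cite[Section 1.2]{BH}, we have $\pi_{*,*}(\MGL/p)=L/p$, and $\pi_{s,w}\hone=0$ for $w<0$. The groups with $s<w$ vanish by Morel's connectivity theorem. So Lemma~\ref{lem:hurewicz} applies to the cofiber of $\one/p\to\alg/p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A map of algebras that is an equivalence modulo $p$ induces an equivalence on $p$-complete modules, and such maps are preserved by base change to $S$. This gives the completed statements. For the remaining one, $C\tau$ is the $p$-completion of the unit of $\alg\Mod(\C)$.
\end{proof}

\section{Elliptic curves in the special fiber}\label{sec:ell}

In this section $k=\C$. We prove Theorem~\ref{thm:neg} by finding maps of positive Chow--Novikov degree, which do not occur between the spheres $T^n\otimes C\tau$.

\begin{lemma}\label{lem:ell}
Let $E$ be an elliptic curve.
\begin{enumerate}
\item The $\Z_p$-module $H_1(E(\C);\Z_p)$ is a subquotient of $\pi_{1,0}(C\tau\otimes E_+)$, compatibly with the endomorphisms of $E$.
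\item The group $\pi_{2,0}(C\tau\otimes(E\times E)_+)$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be an abelian variety of dimension $d$. By Levine's theorem \cite[Theorem 7.1]{Lev}, Betti realization is an isomorphism on the weight zero homotopy groups of $X_+/p^n$. Hence $\pi_{j,0}(\hone\otimes X_+)$ is the $p$-completed $j$th stable homotopy group of $X(\C)_+$. A torus is stably a wedge of spheres, so the Hurewicz map
\[
h\colon\pi_{j,0}(\hone\otimes X_+)\longrightarrow H_j(X(\C);\Z_p)
\]
is surjective.

The cokernel of $\tau\colon\pi_{j,1}(\hone\otimes X_+)\to\pi_{j,0}(\hone\otimes X_+)$ injects into $\pi_{j,0}(C\tau\otimes X_+)$. Since $\tau$ realizes to a unit, $h$ carries multiples of $\tau$ into the image of weight one motivic homology. By duality, that is the image of $\lim_nH^{2d-j,d-1}(X;\Z/p^n)$.

For $X=E$ and $j=1$, this group is zero, which proves (1). For $X=E\times E$ and $j=2$, it is $\lim_n\Pic(X)/p^n=\mathrm{NS}(X)\otimes\Z_p$. This has rank at most $4$, while $H_2$ has rank $6$. This proves (2).
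\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
If $C\tau$ and $C\tau\otimes E_+$ both lay in a heart, then $\pi_{1,0}(C\tau\otimes E_+)$ would vanish. So (2) follows from Lemma~\ref{lem:ell}(1).

For smooth projective $X$, the dual of $X_+$ is connective for the Chow $t$-structure of \cite{BKWX}. Hence $\pi_{j,0}(\one_{c=0}\otimes X_+)=0$ for $j\geq1$, and $\pi_{j,0}((\one_{c=0})^\wedge_p\otimes X_+)=0$ for $j\geq2$. So (3) follows from Lemma~\ref{lem:ell}(2).

For (1), suppose that such a functor exists. Then $H^0(\mathfrak X,\cO_{\mathfrak X})=\pi_{0,0}C\tau=\Z_p$, so $\mathfrak X$ is connected. An invertible perfect complex is locally a shift of a line bundle. Thus every invertible object $M$ of $\Perf(\mathfrak X)$ is a line bundle in a single homological degree $\deg M$. The degree is additive under tensor products, and a nonzero map $M\to M'$ forces $\deg M\leq\deg M'$.

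Let $e$ be the degree of the image of $T\otimes C\tau$. The nonzero class $\alpha_1\in\pi_{2p-3,p-1}C\tau$ is a map $T^{p-1}[-1]\to C\tau$. It gives $(p-1)e-1\leq0$, and so
\[
e\leq1.
\]

Now invert $p$. The cohomology of a perfect complex on $\mathfrak X$ is computed by a cobar complex that is uniformly bounded in the internal homological direction, so it commutes with inverting $p$. We obtain a fully faithful symmetric monoidal functor from compact $C\tau[1/p]$-modules to $\Perf(\mathfrak X[1/p])$. The stack $\mathfrak X[1/p]$ has ring of functions $\Q_p$, so the same rules for degrees apply to it.

Choose an imaginary quadratic field $K$ in which $p$ splits, an embedding $K\subset\Q_p$, and an elliptic curve $E$ with complex multiplication by $K$. The Chow motive of $E$ with coefficients in $K$ decomposes as
\[
\one\oplus E_1\oplus E_2\oplus T,\qquad E_1\otimes E_2\simeq T,
\]
where an endomorphism $a\in K$ of $E$ acts on the summands by $1$, $a$, $\bar a$ and $a\bar a$. Rational motivic spectra over $\C$ are rational motives \cite[Section 16]{CD}, and $C\tau[1/p]$-modules are $\Q_p$-linear. Hence $C\tau[1/p]\otimes E_+$ has the same decomposition, with invertible summands that we again call $E_1$ and $E_2$.

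Take an endomorphism $a\notin\Z$, so that the four scalars above differ from one another except possibly for $1$ and $a\bar a$. Both $a$ and $\bar a$ are eigenvalues on $H_1(E(\C);\Q_p)$. By Lemma~\ref{lem:ell}(1), both $\pi_{1,0}E_1$ and $\pi_{1,0}E_2$ are nonzero. So $\deg E_1\geq1$ and $\deg E_2\geq1$. Therefore
\[
e=\deg E_1+\deg E_2\geq2,
\]
which is a contradiction.
\end{proof}

\section{Further questions}\label{sec:ques}

Theorem~\ref{thm:neg} excludes the two kinds of abelian category that occur in \cite{GWX} and \cite{BKWX}. It does not exclude every abelian category.

\begin{ques}
Do the compact objects of $C\tau\Mod(\C)$ admit any bounded $t$-structure?
\end{ques}

Our proof of Theorem~\ref{thm:epi} uses paved varieties that are not projective, both as covers of quadrics and as the complements $Y\setminus y$. A smaller class of varieties would give a more economical model.

\begin{ques}
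Does Theorem~\ref{thm:main} remain true if $\cV$ is replaced by the category of projective paved varieties, or by the classifying stacks of products of general linear groups? In the second case, a $C\tau$-module would be a sheaf of complexes of comodules with a strict theory of Chern classes.
\end{ques}

\begin{thebibliography}{99}

\bibitem{Aok} K. Aoki, The weight complex functor is symmetric monoidal, Adv. Math. 368 (2020).

\bibitem{Aso} A. Asok, Affine representability of quadrics revisited, arXiv:2104.08208.

\bibitem{ADF} A. Asok, B. Doran and J. Fasel, Smooth models of motivic spheres and the clutching construction, Int. Math. Res. Not. (2017).

\bibitem{AHW2} A. Asok, M. Hoyois and M. Wendt, Affine representability results in $\A^1$-homotopy theory II: principal bundles and homogeneous spaces, Geom. Topol. 22 (2018).

\bibitem{AHW3} A. Asok, M. Hoyois and M. Wendt, Affine representability results in $\A^1$-homotopy theory III: finite fields and complements, Algebr. Geom. 7 (2020).

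\bibitem{Bac} T. Bachmann, Motivic stable homotopy theory is strictly commutative at the characteristic, arXiv:2111.02320.

\bibitem{BBX} T. Bachmann, R. Burklund and Z. Xu, Motivic stable stems and Galois approximations of cellular motivic categories, arXiv:2503.12060.

\bibitem{BH} T. Bachmann and M. J. Hopkins, Motivic Eilenberg--Mac Lane spaces at the characteristic, arXiv:2611.02320.

\bibitem{BKWX} T. Bachmann, H. J. Kong, G. Wang and Z. Xu, The Chow $t$-structure on the $\infty$-category of motivic spectra, Ann. of Math. 195 (2022).

\bibitem{Bon} M. V. Bondarko, Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general), J. K-Theory 6 (2010).

\bibitem{BCKW} U. Bunke, D.-C. Cisinski, D. Kasprowski and C. Winges, Controlled objects in left-exact $\infty$-categories and the Novikov conjecture, arXiv:1911.02338.

\bibitem{BHS} R. Burklund, J. Hahn and A. Senger, Galois reconstruction of Artin--Tate $\mathbb R$-motivic spectra, arXiv:2010.10325.

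\bibitem{CD} D.-C. Cisinski and F. D\'eglise, Triangulated categories of mixed motives, Springer, 2019.

\bibitem{Ghe} B. Gheorghe, The motivic cofiber of $\tau$, Doc. Math. 23 (2018).

\bibitem{GIKR} B. Gheorghe, D. C. Isaksen, A. Krause and N. Ricka, $\C$-motivic modular forms, J. Eur. Math. Soc. 24 (2022).

\bibitem{GWX} B. Gheorghe, G. Wang and Z. Xu, The special fiber of the motivic deformation of the stable homotopy category is algebraic, Acta Math. 226 (2021); arXiv:1809.09290.

\bibitem{GL} N. Guo and F. Liu, The Bass--Quillen conjecture for torsors over valuation rings, arXiv:2503.10163.

\bibitem{HP} P. J. Haine and P. Pstr\k{a}gowski, Spectral weight filtrations, arXiv:2309.15072.

\bibitem{Hov} M. Hovey, Homotopy theory of comodules over a Hopf algebroid, Contemp. Math. 346 (2004).

\bibitem{Hoy1} M. Hoyois, From algebraic cobordism to motivic cohomology, J. Reine Angew. Math. 702 (2015).

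\bibitem{Hoy2} M. Hoyois, The six operations in equivariant motivic homotopy theory, Adv. Math. 305 (2017).

\bibitem{HKO} P. Hu, I. Kriz and K. Ormsby, Convergence of the motivic Adams spectral sequence, J. K-Theory 7 (2011).

\bibitem{Kra} A. Krause, Periodicity in motivic homotopy theory and over $\mathrm{BP}_*\mathrm{BP}$, thesis, Universit\"at Bonn, 2018.

\bibitem{Lev} M. Levine, A comparison of motivic and classical stable homotopy theories, J. Topol. 7 (2014); arXiv:1201.0283.

\bibitem{HA} J. Lurie, Higher algebra, 2017.

\bibitem{MNN} A. Mathew, N. Naumann and J. Noel, Nilpotence and descent in equivariant stable homotopy theory, Adv. Math. 305 (2017).

\bibitem{Pst} P. Pstr\k{a}gowski, Synthetic spectra and the cellular motivic category, Invent. Math. 232 (2023).

\bibitem{Rob} M. Robalo, $K$-theory and the bridge from motives to noncommutative motives, Adv. Math. 269 (2015).

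\bibitem{RO} O. R\"ondigs and P. A. \O stv\ae r, Modules over motivic cohomology, Adv. Math. 219 (2008).

\bibitem{Spi} M. Spitzweck, Algebraic cobordism in mixed characteristic, Homology Homotopy Appl. 22 (2020).

\end{thebibliography}

\end{document}
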